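\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Yt}{\widetilde{\rm Y}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\Large\bf Irreducible characters of the super-Yangian of type $D(2,1;\al)$}
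\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate the $q$-characters of all finite-dimensional irreducible representations of the Yangians of type $D(2,1;\al)$, a family which includes $\Y(\osp_{4|2})$. Odd reflections show that the highest weights are encoded by multicurves on a triangulated surface. We prove that each character is a product of Chebyshev polynomials in the trace functions of the curves. It follows that the Grothendieck ring is the skein algebra of the surface, with the irreducible representations forming its band basis. We also obtain an irreducibility criterion for products of representations.
\end{abstract}

\section{Introduction}\label{sec:int}

We solve the character problem for finite-dimensional irreducible representations of the Yangians of the Lie superalgebras $D(2,1;\al)$, where $\al\in\CC\setminus\{0,-1\}$. The value $\al=1$ corresponds to the orthosymplectic Yangian $\Y(\osp_{4|2})$ of Arnaudon {\it et al.\/}~\cite{aacfr}. The answer is as explicit as the one known for $\sll_2$ \cite{cp}, with strings of spectral parameters replaced by closed curves on a surface.

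For the orthosymplectic Yangians of types $B$ and $D$, Molev and Ragoucy~\cite{mr} and Molev~\cite{m:d} found necessary conditions for a highest weight representation to be finite-dimensional. Huang and Lu~\cite{hl} recently proved that they are sufficient. These theorems do not determine the dimensions, the characters or the tensor products. Explicit expressions are available for particular families, such as the tableau sums of Tsuboi~\cite{tsu} and the $qq$-characters of type $D(2,1;\al)$ of Feigin, Jimbo and Mukhin~\cite{fjm}. We do not know of a closed formula in the literature covering all irreducible representations for any value of $\al$.

Fix numbers $(s_1,s_2,s_3)$ forming a nonzero multiple of $(-1-\al,1,\al)$ and set
\[
c_{ii}=0,\qquad c_{ij}=s_k\quad\text{for}\quad\{i,j,k\}=\{1,2,3\},\qquad
\vp_{ij}(z)=\frac{z-c_{ij}}{z+c_{ij}}.
\]
We use the Drinfeld presentation of the Yangian $\Y$ for the Dynkin diagram with three odd nodes; see Sec.~\ref{sec:def}. It involves three commuting series $h_i(u)$. Their joint eigenvalues, called {\em $\ell$-weights}, belong to the multiplicative group of triples $\psi=(\psi_1(u),\psi_2(u),\psi_3(u))$ with $\psi_i(u)\in1+u^{-1}\CC[[u^{-1}]]$. The {\em $q$-character} $\chi(V)$ of a finite-dimensional representation is the element of the group ring in which the coefficient of $\psi$ is the dimension of its generalized eigenspace; cf.~\cite{fr}. We write $L(\psi)$ for the irreducible representation with the highest weight $\psi$.

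Let $\Ga$ be the quiver with the vertices $(i,a)\in\{1,2,3\}\times\CC$ and the arrows $(i,a)\to(j,a+c_{ij})$ for $i\ne j$. It is an analogue of the quivers of Hernandez and Leclerc~\cite{hle}. To a vertex $p=(j,a)$ we attach the triple
\[
y_p=\big(\vp_{1j}(u-a),\,\vp_{2j}(u-a),\,\vp_{3j}(u-a)\big).
\]
Since $s_1+s_2+s_3=0$, the arrows are partitioned into the cycles
\begin{equation}\label{cycles}
(i,a)\to(j,a+c_{ij})\to(k,a+c_{ij}+c_{jk})\to(i,a),
\end{equation}
and each vertex lies on two of them. Hence $\Ga$ is the quiver of a triangulation, as in \cite{fst}. Namely, take a triangle for each cycle and label its sides clockwise by the vertices of the cycle. Glue the sides with equal labels to get an oriented surface, and delete the vertices of the triangles. We denote the resulting noncompact disconnected surface by $\Sigma$.

A {\em multicurve} is a finite union of disjoint non-contractible simple closed curves on $\Sigma$, possibly empty, considered up to isotopy. We draw it in {\em normal position}, so that each of its segments in a triangle joins two different sides. If $\mu$ crosses the side $p$ exactly $d_p(\mu)$ times, set
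\[
\psi_\mu=\prod_p y_p^{-d_p(\mu)/2};
\]
square roots exist and are unique in the group of triples. For a closed curve $\ga$ which successively crosses the sides $p_1,\dots,p_l$ introduce the {\em trace function} (cf.~\cite[Sec.~12]{fg})
\begin{equation}\label{trace}
T_\ga=\tr\prod_{i=1}^{l}\begin{pmatrix}y_{p_i}^{-1/2}&0\\0&y_{p_i}^{1/2}\end{pmatrix}M_i,
\qquad
M_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad M_-=\begin{pmatrix}1&0\\1&1\end{pmatrix},
\end{equation}
where $M_i=M_+$ if $\ga$ turns left after crossing $p_i$, and $M_i=M_-$ if it turns right.

The idea of \cite{mr} is to make an even root simple by the odd reflections of \cite{lu,m:or}, and then to read off a finite-dimensionality condition from an embedded Yangian of rank one. None of the three positive even roots is simple in our diagram. The three conditions obtained in this way turn out to be the equations which allow segments in the triangles to be joined into curves.

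\begin{thm}\label{thm:nec}
If $L(\psi)$ is finite-dimensional, then $\psi=\psi_\mu$ for a unique multicurve $\mu$.
\end{thm}

Theorem~\ref{thm:nec} is proved in Sec.~\ref{subsec:nec}. Write $L_\mu=L(\psi_\mu)$ and define the Chebyshev polynomials $U_n$ by $U_n(x+x^{-1})=x^n+x^{n-2}+\dots+x^{-n}$, with $U_{-1}=0$. Our main result is the following.

\begin{thm}\label{thm:main}
Let the multicurve $\mu$ consist of $n_j$ parallel copies of $\ga_j$ for $j=1,\dots,J$, where the simple closed curves $\ga_j$ are disjoint and pairwise non-isotopic. Then $L_\mu$ is finite-dimensional and
\begin{equation}\label{char}
\chi(L_\mu)=U_{n_1}(T_{\ga_1})\cdots U_{n_J}(T_{\ga_J}).
\end{equation}
In particular, $\dim L_\mu$ is obtained by setting all $y_p$ equal to $1$.
\end{thm}

For $\al=1$ the resulting list of highest weights is a reformulation of the classification in \cite{hl,m:d}, so that the new statement in this case is \eqref{char}.

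Recall that the commutative {\em skein algebra} of $\Sigma$ is the free abelian group on the multicurves with the following product. One superposes two multicurves, replaces each crossing by the sum of its two smoothings, and replaces each contractible loop by the factor $-2$. The elements $U_{n_1}(\ga_1)\cdots U_{n_J}(\ga_J)$ form its {\em band basis}~\cite{th}.

\begin{cor}\label{cor:ring}
{\rm(i)} A product of $q$-characters of finite-dimensional representations of $\Y$ is again such a $q$-character. The resulting Grothendieck ring is isomorphic to the skein algebra of $\Sigma$, and the irreducible representations correspond to the band basis.

{\rm(ii)} The product $\chi(L_\mu)\chi(L_\nu)$ is an irreducible character if and only if $\mu$ and $\nu$ can be drawn disjointly and no component of $\mu$ is isotopic to a component of $\nu$.
\end{cor}

For $\Y(\osp_{4|2})$ this product is the usual tensor product. For other values of $\al$ we do not use a Hopf structure, and realize the product by specializing a Drinfeld tensor product. Thus the multiplicities in products are computed by resolving crossings, and no nontrivial irreducible representation has an irreducible square. The nonnegativity of the multiplicities agrees with the positivity of the band basis, conjectured in \cite{th} and proved by Queffelec~\cite{q}.

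The proof of Theorem~\ref{thm:main} has two parts. In Sec.~\ref{sec:con} we construct a representation with the character $T_\ga$. We lift $\ga$ through a tower of cyclic coverings until it visits each triangle at most once, write down a module there, and descend by specialization. In Sec.~\ref{sec:char} we show that all composition factors of the relevant products are detected on one face of the Newton polytope, where the calculation reduces to $\sll_2$.

\section{Definitions and preliminaries}\label{sec:def}

Let $\Yt$ be the superalgebra with even generators $h_{i,r}$ and odd generators $e_{i,r}$, $f_{i,r}$, where $i=1,2,3$ and $r\geqslant0$, subject to the following relations. Set $h_i(u)=1+\sum_r h_{i,r}u^{-r-1}$, and define $e_i[g]$ and $f_i[g]$ for polynomials $g(z)$ by linearity from $e_i[z^r]=e_{i,r}$ and $f_i[z^r]=f_{i,r}$. Then
\begin{gather}
[h_i(u),h_j(v)]=0,\qquad [e_{i,r},f_{j,s}]=\de_{ij}\,h_{i,r+s},\label{rel1}\\
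h_i(u)f_j[g]=f_j\big[g\,\vp_{ij}(u-z)\big]h_i(u),\qquad
e_j[g]\,h_i(u)=h_i(u)\,e_j\big[g\,\vp_{ij}(u-z)\big].\label{rel2}
\end{gather}
Here and below the bracket of two elements is the super-commutator, and $\vp_{ij}(u-z)$ is expanded in powers of $u^{-1}$. Relations \eqref{rel2} are the usual Drinfeld relations for the symmetrized Cartan matrix $[2c_{ij}]$. A rescaling of $u$ rescales all $s_i$ simultaneously.

The {\em Yangian} $\Y$ is the quotient of $\Yt$ by the relations $[f_{i,r},f_{i,s}]=0$,
\begin{gather}
(z_i-z_j+c_{ij})f_if_j+(z_i-z_j-c_{ij})f_jf_i=0\qquad(i\ne j),\label{quad}\\
\sum_{\si\in\mathfrak S_3}\sgn\si\cdot s_{\si(2)}\,f_{\si(1)}f_{\si(2)}f_{\si(3)}=0,\label{cubic}
\end{gather}
and their images under the anti-automorphism which swaps $e_{i,r}$ with $f_{i,r}$ and fixes $h_{i,r}$. Relations \eqref{quad} and \eqref{cubic} are to be multiplied by an arbitrary monomial in the variables $z_i$ attached to the letters $f_i$ that occur, and $z_i^rf_i$ is then read as $f_{i,r}$. This is a rational counterpart of the presentation in \cite{hsty}. Representations will be considered up to a change of parity.

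The triples $y_p$ are multiplicatively independent. Indeed, regard divisors of rational functions as elements of the group ring $\ZZ[\CC]$, which is a domain. The map taking a finitely supported vector $k=(k_p)$ to the divisor of $y^k=\prod y_p^{k_p}$ is then given by the $3\times3$ matrix with the entries $[c_{ij}]-[-c_{ij}]$. Its determinant $2\prod_i([s_i]-[-s_i])$ is nonzero.

We will also need curves on coverings of $\Sigma$. Call a quiver $\Qc$ {\em triangulated} if it has no loops, any two vertices are joined by at most one arrow, and its arrows are partitioned into oriented $3$-cycles so that each vertex lies on exactly two of them. It defines a surface in the same way as $\Ga$. The vertices of $\Qc$ are the sides of the triangles and its arrows are their corners. The surface retracts onto the trivalent {\em dual graph} of the triangulation.

By a {\em closed path} we mean a closed edge path in the dual graph without backtracking. It is {\em primitive} if it is not a repetition of a shorter one. Its crossing points with the sides divide it into segments. Each segment cuts a corner, and we orient it along the corresponding arrow. Thus a left turn follows an arrow and a right turn goes against one. Let $d_p$ be the number of crossing points on the side $p$, and let ${\rm out}(x)$ and ${\rm in}(x)$ be the numbers of outgoing and incoming segments at a crossing point $x$. Introduce the integers
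\begin{equation}\label{bp}
b_p=\frac12\sum_{x\ \text{on}\ p}\big({\rm out}(x)-{\rm in}(x)\big)
=\frac12\Big(\sum_{p\to q}d_q-\sum_{q\to p}d_q\Big).
\end{equation}
The two expressions agree because, in a triangle $q\to p\to r\to q$, the difference $d_r-d_q$ equals the number of segments along $p\to r$ minus the number along $q\to p$. We extend the vectors $d$ and $b$ additively to unions of paths.

A set $S$ of crossing points is {\em closed} if $x\in S$ implies $x'\in S$ for every segment $x\to x'$. Let $k(S)$ be the vector which counts the points of $S$ on each side. For $\Qc=\Ga$, formula \eqref{bp} says that $b_{(i,a)}(\mu)$ is the order of the $i$-th component of $\psi_\mu$ at $u=a$, while expanding \eqref{trace} gives
\begin{equation}\label{states}
T_\ga=\psi_\ga\sum_{S\ \text{closed}}y^{k(S)}.
\end{equation}
We write $T_\mu$ for the product of the $T_\ga$ over all components of $\mu$.

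We use two standard facts about curves; see \cite[Ch.~1]{fm} and \cite[Sec.~12]{fg}. First, a non-contractible simple closed curve is represented by a primitive closed path. Second, counting the segments at each corner gives a bijection between multicurves and finitely supported families of nonnegative integers attached to the corners, such that the two triangles adjacent to any side put the same number of points on it. These integers are determined by $d(\mu)$, and hence so is $\mu$. It follows that the vectors $d(\ga_j)$ of disjoint pairwise non-isotopic curves are linearly independent, since a linear relation would give two different multicurves with the same vector $d$.

Finally, set $\omega(k,k')=\sum_{p\to q}k_pk'_q$. For a closed path on $\Sigma$ with the vector $d$ we have
\begin{equation}\label{parity}
\sum_p d_p\equiv\omega(d,d)\equiv0\pmod 2.
\end{equation}
Indeed, adjacent triangles \eqref{cycles} carry opposite cyclic orders of $1,2,3$, so the dual graph is bipartite and $\sum d_p$ is even. If a triangle $\Delta$ contains $w_\Delta$ segments, then its three numbers $d_p$ add up to $2w_\Delta$. Squaring and summing over $\Delta$ gives $\omega(d,d)=2\sum w_\Delta^2-\sum d_p^2$.

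\section{Highest weight representations}\label{sec:hw}

A representation of $\Yt$ has the {\em highest weight} $\psi$ if it is generated by a nonzero vector $\xi$ with $e_{i,r}\xi=0$ and $h_i(u)\xi=\psi_i(u)\xi$. It is then spanned by the monomials in the $f_{i,r}$ applied to $\xi$, and its irreducible quotient $L(\psi)$ depends only on $\psi$.

\begin{prop}\label{prop:hw}
A finite-dimensional irreducible representation of $\Yt$ has the form $L(\psi)$ with rational components $\psi_i(u)$, and it factors through $\Y$.
\end{prop}

\begin{proof}
The matrix $[c_{ij}]$ is nondegenerate, so some generalized joint eigenspace of the $h_{i,0}$ is annihilated by all $e_{j,r}$. It contains a joint eigenvector $\xi$ of the $h_i(u)$. We have $f_i[g]\xi=0$ for some $g\ne0$, and applying $e_{i,r}$ shows that $g(u)\psi_i(u)$ is a polynomial.

Let $R$ be the left hand side of one of the additional relations for the $f_{i,r}$, and suppose that $R$ super-commutes with all $e_{i,r}$ on $L(\psi)$. If $Rv\ne0$ for a weight vector $v$, then $ERv=\pm REv$ is a nonzero multiple of $\xi$ for some monomial $E$ in the $e_{i,r}$. This is impossible for weight reasons, so $R$ acts as zero.

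The bracket with $e_{i,r}$ replaces a letter $f_i$ by $\pm z_i^rh_i(z_i)$ and extracts the coefficient of $z_i^{-1}$. By \eqref{rel2}, it annihilates $[f_{j,s},f_{j,s'}]$ and the left hand side of \eqref{quad}. For \eqref{cubic} we may take $i=1$ by symmetry. Writing $\vp_{1j}$ for $\vp_{1j}(z_1-z_j)$ and moving $h_1(z_1)$ to the right, we find that it is multiplied by
\[
(s_2\vp_{12}\vp_{13}+s_1\vp_{13}+s_3)f_2f_3-(s_3\vp_{12}\vp_{13}+s_1\vp_{12}+s_2)f_3f_2.
\]
This is the left hand side of \eqref{quad} for $(i,j)=(2,3)$ times
\[
\frac{-2s_2s_3}{(z_1-z_2+s_3)(z_1-z_3+s_2)}.
\]
So all relations for the $f_{i,r}$ hold. In the same order, each of their mirror images super-commutes with all $f_{i,r}$ and annihilates $\xi$, and hence acts as zero.
\end{proof}

Thus $\Y$ and $\Yt$ have the same $q$-characters, and we may work with $\Yt$.

The same applies to the $R$-matrix Yangian $\Y(\osp_{4|2})$. Take the parity sequence $010$ and the Gauss decomposition $F(u)D(u)E(u)$ of its generator matrix. By the Drinfeld presentation of Frassek and Tsymbaliuk \cite[Sec.~6]{ft}, this algebra is a quotient of $\Yt$ for $(s_1,s_2,s_3)=(1,-1/2,-1/2)$. The $h_i(u)$ are mapped to shifts of $D_1^{-1}D_2$, $D_2^{-1}D_3$ and $D_2^{-1}D_4$. Its Verma modules are nonzero for all highest weights, so it has the same irreducible modules $L(\psi)$.

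Moreover, $\chi$ is multiplicative for its tensor product, by the usual triangularity argument. With superscripts marking the two tensor factors, the coproduct of $D$ is $D^{(1)}D'D^{(2)}$, where $D'$ is the diagonal Gauss factor of $E^{(1)}F^{(2)}$. The entries of $D'-1$ strictly raise the weight in the first factor, and so do not affect the eigenvalues.

\subsection{Proof of Theorem~\ref{thm:nec}}\label{subsec:nec}

We first show that there are six monic polynomials $P_{ij}(u)$, $i\ne j$, such that
\begin{equation}\label{six}
\psi_i(u)=\frac{P_{ij}(u)}{P_{ji}(u-c_{ij})}\qquad\text{for all}\quad i\ne j.
\end{equation}
Fix a pair $i\ne j$ and rescale $u$ so that $c_{ij}=1/2$. Consider the Yangian $\Y(\gl_{1|2})$ with the parity sequence $101$, in the conventions of \cite{mr}. Its subalgebra $\Y(\sll_{1|2})$, which together with the center generates it, is generated by Gauss currents satisfying \eqref{rel1} and \eqref{rel2} for the two indices $i,j$; see \cite{p,tsy}. Here
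\[
h_i(u)=D_1(u)^{-1}D_2(u),\qquad h_j(u+1/2)=D_2(u)^{-1}D_3(u).
\]
Let $K$ be the irreducible $\Y(\gl_{1|2})$-module whose highest weight $(\la_1,\la_2,\la_3)$ satisfies $\la_2/\la_1=\psi_i(u)$ and $\la_3/\la_2=\psi_j(u+1/2)$. As a module over these currents, $K$ is the irreducible quotient of the span of $\xi\in L(\psi)$ under the generators with the indices $i,j$. Hence $\dim K<\infty$.

Write $\psi_i=B/A$ with coprime monic polynomials $A$ and $B$. By the odd reflection rule \cite[Thm~4.4]{m:or}, the highest weight of $K$ for the parity sequence $011$ is
\[
\Big(\la_2(u)\frac{B(u+1)}{B(u)},\ \ \la_1(u)\frac{A(u+1)}{A(u)},\ \ \la_3(u)\Big).
\]
The last two components form the highest weight of a finite-dimensional module over the embedded Yangian $\Y(\gl_{0|2})$. Therefore
\[
\psi_j(u+1/2)\,\frac{B(u)}{A(u+1)}=\frac{P(u+1)}{P(u)}
\]
for a monic polynomial $P$. The polynomials $P_{ij}(u)=P(u)B(u)$ and $P_{ji}(u)=P(u+1/2)A(u+1/2)$ satisfy \eqref{six} for both orders of the pair.

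Now attach to the arrow $(i,a)\to(j,a+c_{ij})$ the multiplicity of the root $a$ in $P_{ij}$. For a vertex $p=(i,a)$, denote by $w^+_j$ and $w^-_j$ the numbers on the outgoing and incoming arrows which join $p$ to vertices with the first coordinate $j$. By \eqref{six}, the order of $\psi_i$ at $a$ equals
\begin{equation}\label{match}
w^+_j-w^-_j=w^+_k-w^-_k,\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
Hence $w^+_j+w^-_k=w^+_k+w^-_j$. By \eqref{cycles}, this says that the two triangles adjacent to $p$ put the same number of points on it. So our numbers define a multicurve $\mu$. The half-sum of the two sides of \eqref{match} is $b_p(\mu)$, which gives $\psi=\psi_\mu$. Uniqueness follows from the independence of the $y_p$. \qed

\section{Representations associated with curves}\label{sec:con}

To pass to coverings of $\Sigma$ we need a larger class of relations. They are versions of those of the shifted quiver Yangians of \cite{gly,ly}.

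Let $\FF\supset\CC$ be a field. A {\em datum} on a set $I$ is a family of nonzero rational functions $\vp_{pq},\psi_p\in\FF(z)$, $p,q\in I$, with $\vp_{pp}=1$ and $\vp_{pq}(z)\vp_{qp}(-z)=1$. Consider a finite-dimensional space $V=\bigoplus V_k$, graded by finitely supported integer vectors $k=(k_p)_{p\in I}$, where $V_k$ has the parity $\sum k_p$. Suppose that it carries operators $\pi_p[g]$, $e_p[g]$ and $f_p[g]$, which are linear in $g\in\FF[z]$ and vanish for all but finitely many $p$. We require that the $\pi_p[g]$ commute with each other, that $\pi_p[1]=k_p$ on $V_k$, and that
\begin{equation}\label{pi}
\big[\pi_p[g],f_q[g']\big]=\de_{pq}f_q[gg'],\qquad
\big[\pi_p[g],e_q[g']\big]=-\de_{pq}e_q[gg'].
\end{equation}
So $f_p[g]$ increases $k_p$ by one and $e_p[g]$ decreases it by one. For a nonzero rational function $\eta$ define on $V_k$
\[
H_q(\eta;u)=\eta(u)^{k_q}\exp\pi_q\Big[\log\frac{\eta(u-z)}{\eta(u)}\Big],
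\qquad h_p(u)=\psi_p(u)\prod_qH_q(\vp_{pq};u).
\]
The logarithm is expanded in powers of $z$. The coefficient of $z^r$ is $O(u^{-r})$, so these are well-defined Laurent series in $u^{-1}$. The operator $H=H_q(\eta;u)$ is multiplicative in $\eta$ and commutes with $e_p[g]$ and $f_p[g]$ for $p\ne q$. By \eqref{pi},
\begin{equation}\label{Hf}
Hf_q[g]=f_q[g\,\eta(u-z)]\,H,\qquad e_q[g]\,H=H\,e_q[g\,\eta(u-z)].
\end{equation}
The remaining relation is
\begin{equation}\label{ef}
\big[e_p[g],f_q[g']\big]=\de_{pq}\Res\, g(u)g'(u)h_p(u),
\end{equation}
and we use it in two senses. We call $V$ a {\em global module} if \eqref{ef} holds with $\Res$ denoting the coefficient of $u^{-1}$ in the expansion at infinity. We call $V$ a {\em local module} if all the operators vanish on $z^N\FF[z]$ for some $N$, the $\pi_p[z^r]$ with $r\geqslant1$ are nilpotent, and \eqref{ef} holds with the residue at $u=0$. In the local case $h_p(u)$ is a rational function, and power series may be used in place of $g$.

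By {\em $e$-monomials} and {\em $f$-monomials} we mean products of the operators $e_p[z^r]$ and $f_p[z^r]$, respectively.

\begin{lem}\label{lem:irr}
An irreducible local module contains a homogeneous vector $\xi$, annihilated by all $e_p[g]$ and all $\pi_p[z^r]$ with $r\geqslant1$, such that the $f$-monomials applied to $\xi$ span the module. Every nonzero homogeneous vector is taken to a nonzero multiple of $\xi$ by some $e$-monomial.
\end{lem}

\begin{proof}
A suitable $e$-monomial takes a given nonzero homogeneous vector to a nonzero vector of some $V_k$ annihilated by all $e_p[g]$. The space of such vectors in $V_k$ is stable under the commuting nilpotent operators $\pi_p[z^r]$, $r\geqslant1$, so it contains a nonzero vector $\xi$ in their common kernel. The $f$-monomials applied to $\xi$ span a submodule, which must be $V$. Hence $k$ is the smallest degree of $V$ and $V_k=\FF\xi$.
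\end{proof}

The next two lemmas adapt a technique of Gautam and Toledano Laredo~\cite{gtl}, which modifies the currents near their poles by invertible Cartan factors.

\begin{lem}\label{lem:gauge}
Let $(\vp,\psi)$ and $(\vp',\psi')$ be two data on $I$ whose corresponding functions have equal orders at $z=0$. Any local module over the first can be made into a local module over the second, with the same grading and the same submodules.
\end{lem}

\begin{proof}
Set $\eta_{pq}=\vp'_{pq}/\vp_{pq}$ and write $\psi'_p/\psi_p=\rho_p^<\rho_p^>$ with both factors regular and nonzero at $0$. Choose a total order on $I$ and introduce the power series in $u$
\[
G_p^<(u)=\rho_p^<(u)\prod_{q<p}H_q(\eta_{pq};u),\qquad
G_p^>(u)=\rho_p^>(u)\prod_{q>p}H_q(\eta_{pq};u).
\]
Their coefficients commute with $e_p[g]$ and $f_p[g]$. Keep the operators $\pi_p[g]$ and set
\begin{equation}\label{gauge}
e'_p[g]=e_p\big[g(z)\,G_p^<(z)\big],\qquad f'_p[g]=f_p\big[g(z)\,G_p^>(z)\big].
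\end{equation}
Relations \eqref{pi} are preserved. Relation \eqref{ef} holds for $p=q$ because $h'_p=G_p^<G_p^>h_p$. It holds for $p<q$ because then $G_p^<$ commutes with $f_q$ and $G_q^>$ commutes with $e_p$.

Let $p>q$ and attach the variables $z$ and $w$ to $e_p$ and $f_q$. Move both series $G$ to the left by \eqref{Hf}. The product $e'_pf'_q$ acquires the factor $\eta_{qp}(w-z)$, and $f'_qe'_p$ acquires the factor $\eta_{pq}(z-w)^{-1}$. These factors are equal, so the super-commutator vanishes. Finally, \eqref{gauge} is inverted by a transformation of the same kind, so the submodules are unchanged.
\end{proof}

\begin{lem}\label{lem:glob}
Suppose that an additive subgroup $\Lambda\subset\FF$ contains all zeros and poles of a datum $(\vp,\psi)$ on $I$. Let $V$ be a local module over the datum on $I\times\Lambda$ given by
\[
\vp_{(p,a),(q,a')}(z)=\vp_{pq}(z+a-a'),\qquad\psi_{(p,a)}(z)=\psi_p(z+a).
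\]
Then the formulas $X_p[g]=\sum_aX_{(p,a)}[g(z+a)]$ for $X=\pi,e,f$ make $V$ a global module over $(\vp,\psi)$. Each operator $X_{(p,a)}[g']$ has the form $X_p[g]$.
\end{lem}

\begin{proof}
Relations \eqref{pi} are clear. The rational function $h_{(p,a)}(u-a)$ does not depend on $a$. Its poles lie in $\Lambda$ and its expansion at infinity is $h_p(u)$. So \eqref{ef} follows from the residue theorem. The last claim follows from the Chinese remainder theorem.
\end{proof}

Let $\Qc$ be a triangulated quiver and $b=(b_p)$ a finitely supported integer vector. A {\em local $\Qc$-module of type $b$} is a local module over the complex datum
\begin{equation}\label{std}
\psi_p(z)=z^{b_p},\qquad
\vp_{pq}(z)=\begin{cases}z&\text{if}\ q\to p,\\-1/z&\text{if}\ p\to q,\\1&\text{otherwise.}\end{cases}
\end{equation}

\begin{prop}\label{prop:toY}
A local $\Ga$-module $V$ of type $b(\mu)$ carries a representation of $\Yt$ with the character $\psi_\mu\sum_k\dim V_k\cdot y^k$. If the local module is irreducible, then so is this representation.
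\end{prop}

\begin{proof}
Take the datum on $\{1,2,3\}$ formed by the $\vp_{ij}$ and the components of $\psi_\mu$, and let $\Lambda=\CC$. The datum on $\{1,2,3\}\times\CC$ in Lemma~\ref{lem:glob} has the same orders at zero as \eqref{std}. Lemmas~\ref{lem:gauge} and~\ref{lem:glob} therefore give a global module, which is a $\Yt$-module by \eqref{Hf} and \eqref{ef}. The only $\ell$-weight on $V_k$ is $\psi_\mu y^k$. These $\ell$-weights are distinct, so every $\Yt$-submodule is graded. Irreducibility now follows from Lemma~\ref{lem:irr} and the last claim of Lemma~\ref{lem:glob}.
\end{proof}

Attach integers $c_\epsilon$ to the arrows of $\Qc$, with zero sum on each triangle. Let $I$ be the vertex set of $\Qc$. The {\em cyclic covering} $\wh\Qc$ is the triangulated quiver with the vertex set $I\times\ZZ$ and the arrows $(q,a)\to(p,a+c_\epsilon)$ for $\epsilon:q\to p$. The {\em projection} of a vector on $I\times\ZZ$ is obtained by summing over $a$.

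\begin{lem}\label{lem:desc}
For every local $\wh\Qc$-module there is a local $\Qc$-module whose type and multiset of degrees are the projections of those of the given module.
\end{lem}

\begin{proof}
By taking composition factors and direct sums, we may assume that the given module is irreducible. Let $\wh b$ be its type and $\xi$ the vector of Lemma~\ref{lem:irr}, of degree $\wh k$. Extend the scalars to $\FF=\CC(t)$; the module remains irreducible by the same lemma. Consider the datum on $I$ with
\begin{equation}\label{tdatum}
\psi_p(z)=\prod_a(z-at)^{\wh b_{p,a}},\qquad
\vp_{pq}(z)=z-c_\epsilon t,\quad\vp_{qp}(z)=\frac{-1}{z+c_\epsilon t}\quad\text{for}\ \epsilon:q\to p,
\end{equation}
and all other $\vp_{pq}$ equal to $1$. Lemmas~\ref{lem:gauge} and~\ref{lem:glob} with $\Lambda=t\,\ZZ$ produce a global module $W$ over it. The $f$-monomials applied to $\xi$ span $W$ over $\FF$. Let $M$ be their span over $\CC[t]$.

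The operator $\pi_p[z^r]$ multiplies $\xi$ by $\sum_a\wh k_{p,a}(at)^r$, so it preserves $M$ by \eqref{pi}. On each graded component, the coefficients of $h_p(u)$ are polynomials in $t$ and the $\pi_q[z^r]$. Hence they preserve $M$, and so do the $e_p[z^r]$ by \eqref{ef}. For large $N$ all the operators vanish on the multiples of the monic polynomial $\prod_{|a|\leqslant N}(z-at)^N$. Since long $f$-monomials act as zero, $M$ is finitely generated. So its graded components are free over $\CC[t]$, of ranks $\dim W_k$.

The quotient $M/tM$ is a global module over the datum \eqref{std}. Its operators vanish on the multiples of a power of $z$. The $\pi_p[z^r]$ with $r\geqslant1$ are nilpotent on it, because their eigenvalues on $W$ are divisible by $t$. Hence $h_p(u)$ is a Laurent polynomial on $M/tM$, the two meanings of $\Res$ agree, and $M/tM$ is the required local module.
\end{proof}

If all $c_\epsilon$ vanish, then $\wh\Qc$ is a disjoint union of copies of $\Qc$. The super tensor product of local $\Qc$-modules $V^{(1)},\dots,V^{(N)}$ is a local $\wh\Qc$-module, where the $a$-th copy acts on $V^{(a)}$. So Lemma~\ref{lem:desc} gives a local $\Qc$-module whose type is the sum of the types and whose graded dimension is the product of the graded dimensions. We call it a {\em product} of the $V^{(a)}$. It is a version of the fusion product of Hernandez~\cite{h}.

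The modules in the next lemma resemble the crystal representations of \cite{gly,ly}.

\begin{lem}\label{lem:thin}
Let $\ga$ be a closed path for $\Qc$ which visits each triangle at most once. There is a local $\Qc$-module of type $b(\ga)$ with a basis $v_S$ indexed by the closed sets $S$, where $v_S$ has degree $k(S)$.
\end{lem}

\begin{proof}
Each side is crossed at most once, so we regard $S$ as a set of sides. Let all the operators vanish on $z\,\CC[z]$. Set $\si_p=k_p(S)-d_p/2$, which is $\pm1/2$ on the crossed sides and $0$ elsewhere. By \eqref{bp} and \eqref{std},
\[
h_p(u)\,v_S=(-1)^{\#\{r\in S\,:\,p\to r\}}\,u^{m}\,v_S,\qquad m=\sum(\si_q-\si_r),
\]
where the sum is over the two triangles $q\to p\to r\to q$ containing $p$.

Suppose that $p$ is not crossed. Each of these triangles either is not visited or contains the segment $r\to q$, in which case $\si_r\leqslant\si_q$. So $m\geqslant0$, and we set $e_p=f_p=0$.

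Suppose that $p$ is crossed. In each of the two triangles exactly one of $q,r$ is crossed, and the summand is $\pm1/2$. It equals $-1/2$ exactly when $q\notin S$ or $r\in S$, respectively. Thus $m\geqslant-1$, with equality if and only if both $S\cup\{p\}$ and $S\setminus\{p\}$ are closed. In that case the sign in $h_p(u)$ is $(-1)^{{\rm out}(p)}$.

Identify $v_S$ with a monomial in the exterior algebra on the crossed sides. Let $f_p[1]$ and $(-1)^{{\rm out}(p)}e_p[1]$ be the usual creation and annihilation operators, followed by the projection which kills the non-closed sets. The previous paragraph gives \eqref{ef} for $p=q$. For $p\ne q$ it suffices to consider $v_S$ with $p\in S$ and $q\notin S$, such that $S'=(S\cup\{q\})\setminus\{p\}$ is closed. Then $S\cup S'$ and $S\cap S'$ are closed too. So the projections have no effect, and the two operators anticommute on $v_S$.
\end{proof}

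We now remove the restriction on $\ga$ by a tower of infinite cyclic coverings, a device used by Howie~\cite{ho} in combinatorial group theory.

\begin{prop}\label{prop:exist}
The conclusion of Lemma~\ref{lem:thin} holds for every primitive closed path. Consequently, for every multicurve $\mu$ on $\Sigma$ there is a local $\Ga$-module of type $b(\mu)$ with the character $T_\mu$.
\end{prop}

\begin{proof}
Let $\ga$ have length $l$ and let $X$ be its image in the dual graph. The total number $|X|$ of its vertices and edges is at most $2l$. We use induction on $2l-|X|$, for all triangulated quivers at once. The graph $X$ is connected and has no vertices of valence one. If it is a circle, then $\ga$ goes around it once by primitivity, and Lemma~\ref{lem:thin} applies.

Otherwise $H_1(X,\ZZ)$ has rank at least two, so there is a nonzero homomorphism $H_1(X,\ZZ)\to\ZZ$ vanishing on $\ga$. Represent it by an integer cochain on $X$ and extend this by zero to the dual graph. The cochain defines an infinite cyclic covering of the surface. After choosing a lift of each side, its quiver takes the form $\wh\Qc$. The path $\ga$ lifts to a primitive closed path $\wh\ga$ of length $l$, whose image $\wh X$ maps onto $X$. This map is not an isomorphism, because the covering has no section over $X$. Hence $|\wh X|>|X|$, and the induction hypothesis gives a module for $\wh\ga$. The paths $\ga$ and $\wh\ga$ have the same closed sets, and the vectors $b$ and $k(S)$ for $\wh\ga$ project to those for $\ga$. It remains to apply Lemma~\ref{lem:desc}.

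For a multicurve, take a product of the modules of its components and use \eqref{states}.
\end{proof}

The degree zero component of this module is one-dimensional. By Proposition~\ref{prop:toY}, the composition factor containing it is $L_\mu$. We conclude that $L_\mu$ is finite-dimensional, that it comes from an irreducible local $\Ga$-module of type $b(\mu)$, and that
\begin{equation}\label{upper}
\chi(L_\mu)\leqslant T_\mu.
\end{equation}
Inequalities between characters are understood coefficientwise. We denote the local module by $L_\mu$ as well.

\section{Character formula and products of representations}\label{sec:char}

Fix disjoint pairwise non-isotopic curves $\ga_1,\dots,\ga_J$, draw their union in normal position, and set
\[
\de_j=d(\ga_j),\qquad\theta(k)=\sum_{j=1}^J\sum_pb_p(\ga_j)\,k_p.
\]
The next lemma is related to the description of intersection numbers by tropical trace functions in \cite[Sec.~12]{fg}. We give a direct proof.

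\begin{lem}\label{lem:stab}
For a closed set $S$ of crossing points of $\ga_1\cup\dots\cup\ga_J$ we have $\theta(k(S))\leqslant0$. Equality holds if and only if $S$ consists of all crossing points of some of the curves.
\end{lem}

\begin{proof}
Let $1_S$ be the indicator function of $S$. By \eqref{bp},
\[
2\,\theta(k(S))=\sum_{(x,x',\Delta)}\pm1_S(x).
\]
Here $(x,x')$ runs over the ordered pairs of crossing points on a common side, including those with $x=x'$, and $\Delta$ runs over the two triangles adjacent to that side. The sign is plus if the strand entering $\Delta$ at $x'$ turns left, and minus otherwise.

Regard the pairs as the vertices of a graph, and the triples as its half-edges. If the strands entering $\Delta$ at $x$ and $x'$ leave it through the same side, at $\tilde x$ and $\tilde x'$, join $(x,x',\Delta)$ with $(\tilde x,\tilde x',\Delta)$. Otherwise leave the half-edge free. Since $S$ is closed, the two halves of an edge together contribute $-|1_S(x)-1_S(\tilde x)|$.

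Each component of the graph is a cycle or a chain with two free ends. Along a chain the two strands run parallel and do not cross. Where they separate, the left strand turns left and the right strand turns right. The strand of $x'$ is on the left when we travel to one end of the chain, and on the right when we travel to the other. So the two free ends have opposite signs, and contribute $1_S(x_+)-1_S(x_-)$, where $x_\pm$ are the values of $x$ at the ends. By the triangle inequality, the total contribution of the chain is nonpositive. The same is clear for a cycle.

If $1_S$ is constant on each curve, then all contributions vanish. Otherwise, one of the cycles formed by the pairs $(x,x)$ makes a negative contribution.
\end{proof}

Applying the equality case to the collections $\{\ga_j\}$ and $\{\ga_i,\ga_j\}$, we get
\begin{equation}\label{orth}
\sum_pb_p(\ga_i)\,d_p(\ga_j)=0\qquad\text{for all}\quad i,j.
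\end{equation}

By Theorem~\ref{thm:nec} and \eqref{upper}, every $\ell$-weight of a finite-dimensional representation has the form $y^k$ for a unique half-integer vector $k$. Set $\theta(y^k)=\theta(k)$. For a linear combination $\chi$ of such monomials, let $\chi^0$ be the sum of its terms with $\theta=0$. By Lemma~\ref{lem:stab} and \eqref{states}, all monomials of $T_{\ga_j}$ have $\theta\leqslant0$, and
\begin{equation}\label{face}
T_{\ga_j}^0=\psi_{\ga_j}+\psi_{\ga_j}^{-1}.
\end{equation}

\begin{lem}\label{lem:detect}
For every multicurve $\nu$, the monomial $\psi_\nu^{-1}$ occurs in $\chi(L_\nu)$. Hence, if all $\ell$-weights of a finite-dimensional representation $V$ have $\theta\leqslant0$, then the highest weight of every composition factor of $V$ occurs in $\chi(V)^0$.
\end{lem}

\begin{proof}
The monomial $\psi_\nu^{-1}=y^{d(\nu)/2}$ occurs in $T_\nu$. Any other composition factor $L_{\nu'}$ of the module with the character $T_\nu$ has $d(\nu')=d(\nu)-2k$, where $k\ne0$ has nonnegative entries. By \eqref{upper}, the exponents in $\chi(L_{\nu'})$ do not exceed $d(\nu')/2$. So $\psi_\nu^{-1}$ belongs to $L_\nu$. If $L_\nu$ is a composition factor of $V$, then $\theta(\psi_\nu)\leqslant0$ and $\theta(\psi_\nu^{-1})\leqslant0$, so that $\theta(\psi_\nu)=0$.
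\end{proof}

Write $\mu=\sum n_j\ga_j$ for the multicurve with $n_j\geqslant0$ copies of $\ga_j$.

\begin{lem}\label{lem:mult}
If $0\leqslant m_j\leqslant n_j$ for all $j$, then the component of $L_\mu$ of degree $\sum m_j\de_j$ is nonzero. If $n_j\geqslant1$, then the component of degree $\de_j$ is one-dimensional.
\end{lem}

\begin{proof}
List the components of $\mu$ as $\beta_1,\dots,\beta_N$, with the copies of each $\ga_j$ placed consecutively, and set $V^{(a)}=L_{\beta_a}$. Consider
\[
W=\CC(t)\otimes V^{(1)}\otimes\dots\otimes V^{(N)}
\]
as a global module over the datum \eqref{tdatum} with all $c_\epsilon=0$. In Lemma~\ref{lem:gauge} order $I\times\ZZ$ by the second coordinate first, and distribute the factors of $\psi'/\psi$ in the same way. The action then takes the form of the Drinfeld coproduct:
\begin{equation}\label{copr}
\begin{aligned}
f_p[g]&=\sum_af_p^{(a)}\Big[g(z+at)\prod_{a'>a}h_p^{(a')}\big(z+(a-a')t\big)\Big],\\
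e_p[g]&=\sum_ae_p^{(a)}\Big[g(z+at)\prod_{a'<a}h_p^{(a')}\big(z+(a-a')t\big)\Big].
\end{aligned}
\end{equation}

Let $\xi$ be the tensor product of the highest vectors $\xi_a$. For an $f$-monomial $F$ of degree $k$ and an $e$-monomial $E$ of degree $-k$, write $EF\xi=\langle E,F\rangle_t\,\xi$. This scalar is computed from \eqref{pi} and \eqref{ef} by moving the operators $e$ and $\pi$ to the right. So it is a polynomial in $t$, and its value at $t=0$ is the corresponding scalar for $L_\mu$. By Lemma~\ref{lem:irr},
\begin{equation}\label{rank}
\dim(L_\mu)_k={\rm rank}\,\big[\langle E,F\rangle_0\big]_{E,F}.
\end{equation}

By \eqref{upper}, \eqref{face} and Lemma~\ref{lem:detect}, the part of $V^{(a)}$ with $\theta=0$ is spanned by $\xi_a$ and a vector $\zeta_a$ of degree $d(\beta_a)$, and $\theta<0$ on all other degrees. We choose these vectors in the same way for all copies of a curve. The part $W^0$ of $W$ with $\theta=0$ is thus the tensor product of the planes spanned by $\xi_a$ and $\zeta_a$. Both vectors are even by \eqref{parity}. They span one-dimensional graded components, so they are annihilated by the $\pi_p[z^r]$ with $r\geqslant1$. Hence
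\begin{equation}\label{hvalues}
h^{(a)}_p(u)\,\xi_a=u^{b_p(\beta_a)}\xi_a,\qquad
h^{(a)}_p(u)\,\zeta_a=(-1)^{\sum_{p\to q}d_q(\beta_a)}\,u^{-b_p(\beta_a)}\zeta_a.
\end{equation}

Let $F$ be an $f$-monomial of degree $\de_j$. Replace each of its letters $f_p[z^r]$ by $f_p[(z+\tau)^r]$. On a factor with $\beta_a=\ga_j$ the result takes $\xi_a$ to $\Phi_F(\tau)\zeta_a$ for a polynomial $\Phi_F$. Define $\Phi_E$ in the same way for $e$-monomials of degree $-\de_j$, which take $\zeta_a$ to a multiple of $\xi_a$.

Apply $F$ to a basis vector of $W^0$ and expand by \eqref{copr}. Each term lies in $W^0$, so in a nonzero term the degree of the $a$-th factor grows by $0$ or by $d(\beta_a)$. Since the $\de_i$ are linearly independent, all letters of $F$ act on a single factor $a$ with $\beta_a=\ga_j$, and change $\xi_a$ into $\zeta_a$. For this term the product over $a'>a$ in \eqref{copr} is a scalar power series $G_p(z)$, found from \eqref{hvalues}. Multiplying the argument of each letter $f_p$ by $G_p(z)/G_p(0)$ amounts to the conjugation by
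\[
\exp\sum_p\pi^{(a)}_p\big[\log\big(G_p(z)/G_p(0)\big)\big],
\]
and this operator fixes $\xi_a$ and $\zeta_a$. So the coefficient of the term is $\Phi_F(at)\prod_pG_p(0)^{d_p(\ga_j)}$. The powers of $(a-a')t$ cancel by \eqref{orth}, and the coefficient equals
\begin{equation}\label{coef}
\Phi_F(at)\prod_{a'}(-1)^{\omega(\de_j,\,d(\beta_{a'}))},
\end{equation}
where $a'$ runs over the positions $a'>a$ occupied by $\zeta_{a'}$. The same formula holds for $E$, with the positions $a'<a$.

In particular, for monomials of the degrees $\pm\de_j$ we obtain
\[
\langle E,F\rangle_t=\sum_{a:\ \beta_a=\ga_j}\Phi_E(at)\,\Phi_F(at),\qquad
\langle E,F\rangle_0=n_j\,\Phi_E(0)\,\Phi_F(0).
\]
By Lemma~\ref{lem:irr} for $L_{\ga_j}$, there exist $E$ and $F$ with $\Phi_E(0)\Phi_F(0)\ne0$. So \eqref{rank} proves the second claim.

For each $j$ with $n_j\geqslant1$, choose $F_j$ among the monomials with $\Phi_F(0)\ne0$ so that the sum of its exponents of $z$ is minimal. The binomial expansion of the $(z+\tau)^r$ shows that $\Phi_{F_j}$ is a nonzero constant. Choose $E_j$ similarly. By \eqref{parity}, the copies of $\ga_j$ contribute no sign to \eqref{coef}. The sign contributed by the other curves depends only on the degree of the vector, because the copies are placed consecutively.

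Therefore, on each graded component of $W^0$, the operators $F_j$ and $E_j$ are nonzero complex multiples of the standard lowering and raising operators of $\sll_2$ on the $n_j$ planes attached to $\ga_j$. It follows that
\[
\Big\langle\prod_jE_j^{m_j},\ \prod_jF_j^{m_j}\Big\rangle_t=C\prod_j(m_j!)^2\binom{n_j}{m_j}
\]
with $C\in\CC\setminus\{0\}$. Now \eqref{rank} proves the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Denote the right hand side of \eqref{char} by $B_\mu$. By \eqref{face},
\begin{equation}\label{Bface}
B_\mu^0=\psi_\mu\sum_{0\leqslant m_j\leqslant n_j}y^{m_1\de_1+\dots+m_J\de_J},
\end{equation}
and the monomials in this sum are distinct. Lemma~\ref{lem:mult} gives $\chi(L_\mu)^0\geqslant B_\mu^0$.

We use induction on $\sum n_j$, the empty multicurve giving the trivial representation. Choose $j$ with $n_j\geqslant1$. Let $V$ be a product of $L_{\mu-\ga_j}$ and the module with the character $T_{\ga_j}$. By the induction hypothesis and the recurrence $xU_{n-1}(x)=U_n(x)+U_{n-2}(x)$,
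\[
\chi(V)=B_\mu+B_{\mu-2\ga_j},
\]
where the second summand is zero if $n_j=1$. All $\ell$-weights of $V$ have $\theta\leqslant0$, and $L_\mu$ is a composition factor of $V$. Let $V'$ be the direct sum of the remaining composition factors. Then
\begin{equation}\label{rest}
\chi(V')^0\leqslant B^0_{\mu-2\ga_j}.
\end{equation}
If $n_j=1$, then $V'=0$ by Lemma~\ref{lem:detect}, as required.

Let $n_j\geqslant2$. The monomial $\psi'=\psi_\mu y^{\de_j}=\psi_{\mu-2\ga_j}$ occurs twice in $\chi(V)$, and once in $\chi(L_\mu)$ by Lemma~\ref{lem:mult}. So it occurs in some composition factor $L_\nu$ of $V'$. By \eqref{upper}, we have $\psi'=\psi_\nu y^k$ with a nonnegative vector $k$. By Lemma~\ref{lem:detect} and \eqref{rest}, we also have $\psi_\nu=\psi'y^{k'}$ with a nonnegative vector $k'$. Hence $\nu=\mu-2\ga_j$, and $\chi(L_\nu)=B_{\mu-2\ga_j}$ by induction. This exhausts the right hand side of \eqref{rest}, so Lemma~\ref{lem:detect} shows that $V'$ has no further composition factors. Thus $\chi(L_\mu)=B_\mu$.
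\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ring}]
(i) Every finite-dimensional irreducible representation comes from a local $\Ga$-module, so products of characters are realized by Lemma~\ref{lem:desc} and Propositions~\ref{prop:toY} and~\ref{prop:hw}. The map $\mu\mapsto T_\mu$ is a ring homomorphism on the skein algebra. This is the skein relation for trace functions, that is, the case $A=1$ of the trace homomorphism of \cite{bw}, applied to a finite union of triangles containing the given curves. By Theorems~\ref{thm:nec} and~\ref{thm:main}, it takes the band basis bijectively to the set of irreducible characters. These are linearly independent, since their highest weights are distinct.

(ii) Sufficiency is immediate from \eqref{char}. Conversely, let $\chi(L_\mu)\chi(L_\nu)=\chi(L_\la)$ with $\la=\sum n_j\ga_j$, and define $\theta$ by the curves $\ga_j$. Then $\psi_\la=\psi_\mu\psi_\nu$. By Lemma~\ref{lem:detect}, both $\psi_\mu^{-1}\psi_\nu=\psi_\la y^{d(\mu)}$ and its inverse occur in $\chi(L_\la)$, so $\theta$ vanishes on this monomial. By \eqref{Bface}, we get $d(\mu)=\sum m_j\de_j$ with $0\leqslant m_j\leqslant n_j$. Hence $\mu=\sum m_j\ga_j$ and $\nu=\sum(n_j-m_j)\ga_j$, and these multicurves can be drawn disjointly. Counting the terms with $\theta=0$ gives
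\[
\prod_j(m_j+1)(n_j-m_j+1)=\prod_j(n_j+1),
\]
so that each $m_j$ equals $0$ or $n_j$.
\end{proof}

\begin{remark}
For every $\al$, the closed path
\[
(1,0)\to(2,s_3)\leftarrow(3,s_3-s_1)\to(1,-2s_1)\leftarrow(2,s_2-s_1)\to(3,s_2)\leftarrow(1,0)
\]
crosses six different sides, so it is a simple curve $\ga$. We find $\dim L_\ga=\tr(M_+M_-)^3=18$, which is the dimension of $D(2,1;\al)\oplus\CC$. Its parallel copies give $\dim L_{2\ga}=323$ and $\dim L_{3\ga}=5796$.

For $\Y(\osp_{4|2})$ there is also the shorter curve $\beta$ given by
\[
(1,0)\to(2,-1/2)\to(1,-1)\leftarrow(3,-1/2)\leftarrow(1,0).
\]
It corresponds to the vector representation, of dimension $\tr M_+^2M_-^2=6$. The tensor square of $L_\beta$ has composition factors of dimensions $35$ and $1$. The curve $\beta$ meets its translate by $1$ in a single point. The two smoothings have the dimensions $\tr M_+^4M_-^4=18$ and $\tr(M_+M_-)^3=18$, in agreement with the fact that the orthosymplectic $R$-matrix $R(u)$ has rank $18$ at $u=\pm1$ in this case.
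\end{remark}

\end{document}
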